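\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\title{The maximum of a smooth Gaussian field in any dimension:
jet reduction, smooth densities, and Edgeworth expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}
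\begin{document}
\maketitle

\begin{abstract}
We prove that the maximum of a smooth Gaussian field with nondegenerate
jets, over a compact subset of a manifold of any dimension, has an
infinitely differentiable density. Aza\"is and Wschebor proved this for
one-parameter processes; for fields, their method gave at most two
derivatives of the distribution function. Our bounds require no regularity
of the parameter set or of the mean. More generally, the probability that
the field stays between two arbitrary barriers is a smooth function of an
additive trend, with derivatives bounded uniformly in the barriers. The
proof reduces this probability, with an error of arbitrarily high order,
to functionals that are discontinuous only in a bounded number of jets,
and smooths these by Gaussian regression. For centered fields with
singular jet laws, the density is smooth except possibly at level zero.
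For sums of independent smooth fields with nondegenerate jets, we deduce a
Berry--Esseen bound of order $n^{-1/2}$ without logarithmic factors and,
under a Cram\'er condition, Edgeworth expansions of every order for the
maximum and the uniform norm.
\end{abstract}

\section{Introduction}
The maximum of a random field is the usual statistic for building
simultaneous confidence bands and for testing for a signal of unknown
location \cite{AT,AW09}. For a Gaussian field $\mu+Z$ on a set $T$, these
procedures are calibrated by the distribution function
\begin{equation}\label{eq:F}
F(u)=\PP\Bigl\{\sup_{t\in T}\bigl(\mu(t)+Z(t)\bigr)\le u\Bigr\},
\end{equation}
and corrections for non-normal data involve derivatives of such
probabilities of order three and higher. Tsirelson \cite{Ts} showed in
great generality that $F$ has a density to the right of the lower end of
its support. When $T$ is an interval, Aza\"is and Wschebor \cite{AW01}
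proved that $F$ is of class $C^k$ if the paths are of class $C^{2k}$ and
the jets at distinct points are jointly nondegenerate. For fields with
$d\ge2$ parameters they obtained a partial extension, with an implicit
formula for $F'$ and, in some cases, a second derivative; see \cite{AW05}
and \cite[Chapter~7]{AW09}. To our knowledge, it has remained open whether
$F$ has derivatives of all orders when $d\ge2$.

The answer would be immediate if constants belonged to the Cameron--Martin
space of $Z$. Localized forms of this observation treat the Brownian sheet
and fractional Brownian motion \cite{FN,LN}. For smooth fields it can fail
even locally. With covariance $e^{-|t-t'|^2/2}$, Cameron--Martin functions
are analytic and square integrable on $\R^d$, so none equals $1$ on an
open set, and the laws of the fields $Z-u$ are mutually singular.
Differentiating the implicit formula meets another obstacle. Each
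derivative conditions on one more point at which the field touches the
level, and these points may collide from any direction.

Related to our approach is an idea of Cheng, Yu and Cao
\cite[Proposition~6.2]{CYC} concerning the height of a local maximum at a
prescribed point of a surface. They condition on the derivatives first, so
that the height becomes a function of the Hessian plus independent Gaussian
noise. The nonsmooth peak constraint then sits in a fixed weight, and the
parameters enter through a nondegenerate Gaussian factor. They do not
consider the global maximum, which is not determined by any finite jet. We
show that it can nevertheless be treated by Gaussian regression, applied to
jets of high order at several points at once.

We obtain three groups of results.
\begin{enumerate}
\item \textit{Smoothness of the law of the maximum in every dimension.}
Under the nondegeneracy hypothesis of \cite{AW05},
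Theorem~\ref{thm:max} shows that the maximum of a smooth field has a
density in the Schwartz class. The bounds on the derivatives are uniform
over all subsets $T$ of a compact set and all bounded means $\mu$. They
therefore cover corners, fractal sets and arbitrarily fine grids.
Theorem~\ref{thm:smooth} gives smoothness with respect to every smooth
trend, and Corollary~\ref{cor:cov} gives Lipschitz dependence on the
covariance. All three rest on the reduction in Theorem~\ref{thm:reduction}.

\item \textit{Singular jet laws.} For centered fields,
Theorem~\ref{thm:singular} gives smoothness away from level zero with no
nondegeneracy assumption. An example shows that level zero must be
excluded, and that a nonzero mean can move the singularity to any level.

\item \textit{Edgeworth expansions for suprema.}
Theorem~\ref{thm:edge} treats normalized sums of $n$ independent smooth
fields, uniformly over all upper and lower barriers. It gives the rate
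$n^{-1/2}$ and, under a Cram\'er condition, expansions of every order. The
classical expansions in Banach spaces require smooth functionals or smooth
norms \cite{Go,BGPR}, which excludes the uniform norm. Koike \cite{Ko}
obtains a first correction term over high-dimensional rectangles for
summands with Stein kernels. The recent sharp bounds for rectangles
\cite{ArLo,CCKK} need far weaker assumptions than ours. After
discretization they give $n^{-1/2}\log^{3/2}n$ for bounded smooth
summands, and no correction terms.
\end{enumerate}

We do not optimize the smoothness required of the paths. For $F\in C^k$
our proof uses $O_d(k^3)$ derivatives, against $2k$ in \cite{AW01} for an
interval. The constants come from a compactness argument and are not
explicit.

Sections~\ref{sec:model} and~\ref{sec:regression} set up the model and the
regression. Section~\ref{sec:reduction} proves the reduction and the
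smoothness theorems, Section~\ref{sec:singular} treats singular jet laws,
and Section~\ref{sec:sums} treats sums. Section~\ref{sec:discussion} lists
remaining questions, and Appendix~\ref{app} proves two classical estimates
in the form we use.

\section{Band probabilities}\label{sec:model}

\subsection{Model and assumptions}
Let $I=[0,1]^d$, and equip $C^p(I)$ with the norm
$\norm\omega_p=\max_{|\gamma|\le p}\sup_I|\partial^\gamma\omega|$. A
\emph{jet functional} of order at most $p$ is a finite linear combination
of the maps $\omega\mapsto\partial^\gamma\omega(t)$, with $t\in I$ and
$|\gamma|\le p$.

\begin{assumption}[Hypothesis $(H_p)$]
The field $Z$ is centered and Gaussian, its paths lie in $C^p(I)$, and
$\Var(\Lambda Z)>0$ for every nonzero jet functional $\Lambda$ of order at
most $p$.
\end{assumption}

This is the hypothesis used in \cite{AW05}. It holds for all $p$ if $Z$ is
stationary and its spectral measure has finite moments of all orders and a
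nonzero absolutely continuous part. Indeed, $\Var(\Lambda Z)$ is then the
spectral integral of the nonzero analytic function
$x\mapsto|\Lambda e^{\ii\langle x,\cdot\rangle}|^2$.

Given arbitrary functions $a:I\to[-\infty,\infty)$ and
$b:I\to(-\infty,\infty]$, we call the closed set
\[
A=\{\omega\in C(I):a\le\omega\le b\}
\]
a \emph{band}, and we write $G_A(v)=\PP\{Z+v\in A\}$. Translates of bands
are bands. If $a=-\infty$, $b=-\mu$ on $T$ and $b=\infty$ off $T$, then
the function in \eqref{eq:F} is
\begin{equation}\label{eq:FG}
F(u)=G_A(-u),
\end{equation}
where $-u$ is regarded as a constant function. For $E\subset I$, the
violation of the barriers on $E$ is
\[
M_E(\omega)=\max\Bigl\{\sup_E(\omega-b),\ \sup_E(a-\omega)\Bigr\}.
\]
If $A$ is nonempty, each of these two one-sided suprema is either
identically $-\infty$ or a finite, $1$-Lipschitz function of
$\omega\in C(I)$.

\subsection{Fields on manifolds}
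Because the barriers are arbitrary, working on a cube loses no generality.

\begin{lemma}[Extension to a cube]\label{lem:extension}
Let $T_0$ be a compact subset of a smooth $d$-manifold $\mathcal M$,
embedded in $\R^{2d+1}$. Let $Z$ be a centered Gaussian field on
$\mathcal M$ with $C^p$ paths that satisfies $(H_p)$ for jet functionals
supported in $T_0$. Then some Gaussian field on $\R^{2d+1}$ agrees with
$Z$ on $T_0$ and satisfies $(H_p)$ everywhere.
\end{lemma}
\begin{proof}
Let $\pi$ be the projection of a tubular neighborhood onto $\mathcal M$.
Let $\chi$ be a smooth function, compactly supported in that neighborhood
and equal to $1$ near $T_0$. Let $r_0$ be smooth with zero set $T_0$, and
put $r_i(x)=\chi(x)(x-\pi x)_i$ for $1\le i\le2d+1$. Set
\[
\widetilde Z=\chi\cdot(Z\circ\pi)+\sum_{i=0}^{2d+1}r_iZ_i,
\]
where the $Z_i$ are centered Gaussian fields with covariance
$e^{-|x-x'|^2/2}$, independent of each other and of $Z$. Suppose
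$\Var(\Lambda\widetilde Z)=0$. By independence and the nondegeneracy of the
$Z_i$, we have $\Lambda(r_ig)=0$ for every $i$ and every smooth $g$. The
case $i=0$ shows that $\Lambda$ is supported in $T_0$. Near $T_0$, a smooth
$\omega$ satisfies $\omega-\omega\circ\pi=\sum_{i\ge1}r_ig_i$ with smooth
$g_i$, so $\Lambda\omega=\Lambda(\omega\circ\pi)$. The jet functional
$g\mapsto\Lambda(g\circ\pi)$ on $\mathcal M$ annihilates $Z$ and is
therefore zero. Hence $\Lambda=0$.
\end{proof}

A compact manifold with boundary is included, after extending the paths to
a collar by a linear extension operator.

\section{Multipoint jets and Gaussian regression}\label{sec:regression}
Fix integers $Q,m\ge1$, put $p=Qm$, and assume $(H_p)$. Constants may
depend on $d,Q,m$, on orders of differentiation and on the laws of the
fields. They never depend on the band, on the positions of points, or on
the scales $\rho$ and $\delta$ below. We write $O(\delta^\infty)$ for a
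quantity that is $O(\delta^l)$ for every $l$, and $D^j$ for the $j$th
Fr\'echet derivative on $C^p(I)$.

\subsection{Uniform nondegeneracy}
For a set $S\subset I$ of at most $Q$ points, let $V_S$ be the space of jet
functionals of order less than $m$ supported in $S$. Fix a Euclidean norm
on the space $\Pcal_p$ of polynomials of degree at most $p$, and let
$|\Lambda|$ be the dual norm of the restriction of $\Lambda$ to $\Pcal_p$.
In this normalization the jets remain nondegenerate when points collide.
The use of Kergin interpolation for this purpose follows Gass and Stecconi
\cite{GS} and Ancona and Letendre \cite{AnLe}.

\begin{lemma}[Colliding jets]\label{lem:jets}
There are $C,\varepsilon_*>0$ such that, for all such $S$ and all
$\Lambda\in V_S$,
\begin{equation}\label{eq:jets}
|\Lambda\omega|\le C|\Lambda|\,\norm\omega_p,\qquad
\Var(\Lambda Z)\ge\varepsilon_*|\Lambda|^2.
\end{equation}
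\end{lemma}
\begin{proof}
List each point of $S$ exactly $m$ times, as $x_0,\dots,x_r$, so that
$r<p$. The Kergin interpolant of $\omega$ is the polynomial
\[
\Pi\omega(t)=\sum_{j=0}^r\int
\nabla^j\omega(\sigma_0x_0+\dots+\sigma_jx_j)
[t-x_0,\dots,t-x_{j-1}]\dd\sigma,
\]
where the $j$th integral is over the standard simplex, of volume $1/j!$.
It has the same derivatives of order less than $m$ as $\omega$ at each
point of $S$ \cite{Ke,MM}. Thus $\Lambda\omega=\Lambda\Pi\omega$, and the
formula gives the first bound.

If the second bound failed, there would be $\Lambda_i\in V_{S_i}$ with
$|\Lambda_i|=1$ and $\Var(\Lambda_iZ)\to0$. Along a subsequence the points
of $S_i$ converge and, by the first bound, $\Lambda_i$ converges weak-$*$
on the separable space $C^p(I)$ to some $\Lambda$. Since $\Pcal_p$ is
finite dimensional, $|\Lambda|=1$. The limit is a distribution of order at
most $p$ with finite support, hence a jet functional. Finally,
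$\Lambda_iZ$ tends to $\Lambda Z$ almost surely and to $0$ in $L^2$, which
contradicts $(H_p)$.
\end{proof}

The constant $\varepsilon_*$ plays the role of the residual variance in
\cite{CYC}. For example, the residual of $Z(t)$ after regression on its
derivatives of orders $1,\dots,m-1$ at $t$ is $\Lambda Z$, where
$\Lambda\in V_{\{t\}}$ and $\Lambda1=1$. Hence
\begin{equation}\label{eq:noise}
\Var\bigl(Z(t)\mid\partial^\gamma Z(t),\ 0<|\gamma|<m\bigr)
\ge\varepsilon_*/C.
\end{equation}
By \eqref{eq:jets}, $|\cdot|$ is a Euclidean norm on $V_S$. Choose an
orthonormal basis $(\Lambda_i)$ and set $J_S\omega=(\Lambda_i\omega)_i$.
This vector determines the Taylor polynomials of $\omega$ of degree $m-1$
at the points of $S$. Moreover $|J_S\omega|\le C\norm\omega_p$, and the
covariance matrix of $J_SZ$ has its spectrum in $[\varepsilon_*,C]$.

\subsection{Regression representation}
Let $0<\delta<1$. A functional on $C^p(I)$ is \emph{elementary} at scale
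$\delta$ if it has the form
\begin{equation}\label{eq:elementary}
\Phi(\omega)=f(J_S\omega)\,\psi(\omega),\qquad |f|\le1,\qquad
\sup\norm{D^j\psi}\le C_j\delta^{-2j}\quad(j\ge0),
\end{equation}
where $S$ has at most $Q$ points, $f$ is only Borel and $\psi$ is smooth.
It is \emph{admissible} if it is a linear combination of elementary
functionals whose coefficients have absolute sum at most $C/\delta$. We
write $\overline\Phi(v)=\E\,\Phi(Z+v)$.

\begin{proposition}[Regression on the jets]\label{prop:regression}
For $\Phi$ as in \eqref{eq:elementary}, there is a smooth function $w$,
not depending on $f$, such that
\begin{equation}\label{eq:w}
\overline\Phi(v)=\int f(x)\,w(x,v)\dd x,\qquad
\sup_v\int\norm{D^j_{(x,v)}w(x,v)}\dd x\le C_j\delta^{-2j}.
\end{equation}
Consequently, for every admissible $\Phi$, the function $\overline\Phi$ is
smooth on $C^p(I)$ and
$\sup\norm{D^j\overline\Phi}\le C_j\delta^{-1-2j}$.
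\end{proposition}
\begin{proof}
Write $J=J_S$, and let $\Sigma$ and $\varphi$ be the covariance and the
density of $JZ$. The regression map $Hx=\E[Z\,(JZ)^\top]\Sigma^{-1}x$ takes
values in $C^p(I)$ and has norm at most $C$. The residual $Z^\perp=Z-HJZ$
is independent of $JZ$. The substitution $x=JZ+Jv$ gives the
representation with
\[
w(x,v)=\varphi(x-Jv)\;\E\,\psi\bigl(Z^\perp+v+H(x-Jv)\bigr).
\]
The derivatives of $\varphi$ have uniform Gaussian bounds, and a derivative
of order $j$ of the second factor is at most $C_j\delta^{-2j}$. This proves
the estimate and justifies differentiation under the integral.
\end{proof}

Like the peak weight in \cite{CYC}, the function $f$ is never
differentiated.

\subsection{Simultaneous near contacts}
Let $1/\rho$ be an integer, and divide $I$ into $N=\rho^{-d}$ closed cubes
of side $\rho$, called \emph{cells}. The next lemma shows that the field
rarely comes close to touching the barriers in many cells.

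\begin{lemma}[Near contacts]\label{lem:contacts}
Suppose $Q=2^dq$ for an integer $q$. For every nonempty band, every
$v\in C(I)$, every $s>0$ and every family $\mathcal S$ of $Q$ cells,
\[
\PP\bigl\{|M_c(Z+v)|\le s\text{ for all }c\in\mathcal S\bigr\}
\le C\bigl(s\rho^{-(2d+1)q}\bigr)^q.
\]
\end{lemma}
\begin{proof}
Absorb $v$ into the barriers. Some $q$ cells of $\mathcal S$ have grid
indices of the same parity in each coordinate, so they are at mutual
distance at least $\rho$. Divide each of them into at most $C\rho^{-2qd}$
subcubes of diameter at most $c_1\rho^{2q}$, where $c_1$ is chosen below.
If $|M_c|\le s$, then a one-sided supremum over some subcube of $c$ lies in
$[-s,s]$. There are at most $C\rho^{-2q^2d}$ ways to choose a subcube $E_i$
and a side in each of the $q$ cells. Fix one choice, denote the one-sided
suprema by $m_1,\dots,m_q$, and pick $t_i\in E_i$.

The polynomials
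$\ell_i(t)=\prod_{j\ne i}\langle t-t_j,t_i-t_j\rangle/|t_i-t_j|^2$ lie in
$\Pcal_p$, have norm at most $C\rho^{-q}$, and satisfy
$\ell_i(t_j)=\ind_{\{i=j\}}$. Thus the functional
$\Lambda\omega=\sum_i\lambda_i\omega(t_i)$ has
$|\Lambda|\ge\rho^q|\lambda|/C$. By \eqref{eq:jets}, the covariance of
$x=(Z(t_i))_i$ has smallest eigenvalue at least $\rho^{2q}/C$. Hence the
density of $x$ is at most $C\rho^{-q^2}$, and regression gives
\[
Z=\sum_jx_jh_j+Z^\perp,\qquad h_j(t_i)=\ind_{\{i=j\}},\qquad
\norm{h_j}_1\le C\rho^{-2q},
\]
with $Z^\perp$ independent of $x$. Choose $c_1$ so small that
$\sum_j|h_j-h_j(t_i)|\le1/2$ on $E_i$. For fixed $Z^\perp$, we then have
\[
\bigl|m_i(x)-m_i(x')\mp(x_i-x_i')\bigr|\le\tfrac12|x-x'|_\infty,
\]
where the sign is given by the chosen side. If all $m_i(x)$ and $m_i(x')$
lie in $[-s,s]$, it follows that $|x-x'|_\infty\le4s$. The conditional
probability of $\{\max_i|m_i|\le s\}$ is therefore at most
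$C(4s)^q\rho^{-q^2}$. Summing over the choices proves the lemma.
\end{proof}

Table~\ref{tab:notation} lists the symbols used in the remaining sections.

\begin{table}[htbp]
\centering\small
\caption{Notation.}\label{tab:notation}
\begin{tabular}{@{}lll@{}}
\toprule
Symbol & Meaning & Defined in\\
\midrule
$A$, $G_A$, $M_E$ & band, its probability, violation on $E$
 & \S\ref{sec:model}\\
$V_S$, $J_S$, $\varepsilon_*$ & jet functionals, normalized jet, variance bound
 & \S\ref{sec:regression}\\
$\delta$, $\rho$, $N$ & smoothing scale, cell size, number of cells
 & \S\ref{sec:regression}\\
$K$, $Q$, $m$, $p$ & accuracy, number of points, jet length, path smoothness
 & \eqref{eq:parameters}\\
$\Gamma$, $\Ecal$ & approximation of $\ind_A$, error majorant
 & Theorem~\ref{thm:reduction}\\
\bottomrule
\end{tabular}
\end{table}

\section{Jet reduction and smoothness of the maximum}\label{sec:reduction}

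\subsection{Reduction theorem}
Given an integer $K\ge1$, set
\begin{equation}\label{eq:parameters}
q=2K+2,\qquad Q=2^dq,\qquad m=4dQ(K+3),\qquad p=Qm.
\end{equation}
In the next theorem the accuracy improves with $K$, while the powers of
$\delta$ in the definition of admissibility stay fixed.

\begin{theorem}[Reduction to boundedly many jets]\label{thm:reduction}
Assume $(H_p)$. There is $\delta_0>0$ such that, for $0<\delta\le\delta_0$
and every band $A$, there are functionals $\Gamma$ and $\Ecal\ge0$,
admissible at scale $\delta$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $\norm\omega_p\le1/\delta$ and
$\norm{\omega'-\omega}_0\le\delta^{K+1}$, then
$|\ind_A(\omega')-\Gamma(\omega)|\le\Ecal(\omega)$.
\item If $\norm v_p\le2$, then $\overline\Ecal(v)\le C\delta^K$.
\end{enumerate}
\end{theorem}
\begin{proof}
If $A$ is empty, take $\Gamma=\Ecal=0$. Otherwise use cells with
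$1/\rho=\lceil\delta^{-1/(4dQ)}\rceil$. Since $(2d+1)q\le2dQ$,
\begin{equation}\label{eq:scales}
\rho^{-(2d+1)q}\le N^{2Q}\le C\delta^{-1/2},\qquad\rho^m\le\delta^{K+3}.
\end{equation}
Discard the cells with $M_c\equiv-\infty$.

\emph{Step 1: Taylor polynomials.} Let $\omega_c$ be the Taylor polynomial
of $\omega$ of degree $m-1$ at the center $t_c$ of $c$, and put
\[
L_c(\omega)=M_c(\omega_c),\qquad\iota_c=\ind_{\{L_c\le0\}},\qquad
\tau=2\delta^{K+1}.
\]
If $\norm\omega_p\le1/\delta$ and $\delta_0$ is small, then
$|\omega-\omega_c|\le C\rho^m/\delta\le\delta^{K+1}$ on $c$. For
$\omega,\omega'$ as in (i), this gives $|M_c(\omega')-L_c(\omega)|\le\tau$.
Since $\omega'\in A$ exactly when all $M_c(\omega')\le0$,
\begin{equation}\label{eq:step1}
\Bigl|\ind_A(\omega')-\prod_c\iota_c(\omega)\Bigr|
\le\sum_c\ind_{\{|L_c(\omega)|\le\tau\}}.
\end{equation}

\emph{Step 2: smooth cutoffs.} The function $M_c$ is $1$-Lipschitz on the
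finite-dimensional space $(\Pcal_{m-1},\norm\cdot_0)$. Convolve it with a
fixed smooth probability density, rescaled to be supported in the ball of
radius $\delta$, and evaluate the result at $\omega_c$. This defines
$\widetilde L_c(\omega)$, with $|\widetilde L_c-L_c|\le\delta$ and
$\norm{D^j\widetilde L_c}\le C_j\delta^{1-j}$ for $j\ge1$.

Fix smooth functions $\chi_0,\chi_1:\R\to[0,1]$ such that $\chi_0=1$ on
$(-\infty,-1]$, $\chi_0=0$ on $[1,\infty)$, $\chi_1=1$ on $[-1,1]$ and
$\chi_1=0$ off $[-2,2]$. Put
\[
\psi_c=\chi_0(\widetilde L_c/\delta),\qquad
\vartheta_c=\chi_1(\widetilde L_c/\delta).
\]
If $|\widetilde L_c|>\delta$, then $L_c$ has the sign of $\widetilde L_c$
and $\iota_c=\psi_c$. Hence
\begin{equation}\label{eq:active}
\iota_c\ne\psi_c\ \Longrightarrow\ \vartheta_c=1,\qquad\qquad
\vartheta_c\ne0\ \Longrightarrow\ |L_c|\le3\delta.
\end{equation}
By the Leibniz rule, a product of at most $N$ of these cutoffs has $j$th
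derivative at most $C_j(N/\delta)^j\le C_j'\delta^{-2j}$.

\emph{Step 3: truncated expansion.} Expand
$\prod_c\iota_c=\prod_c\{\psi_c+(\iota_c-\psi_c)\}$ as a sum over families
$\mathcal S$ of cells, and keep the small families:
\[
\Gamma=\sum_{|\mathcal S|<Q}\ \prod_{c\in\mathcal S}(\iota_c-\psi_c)
\prod_{c\notin\mathcal S}\psi_c,\qquad
\Ecal=\sum_c\ind_{\{|L_c|\le\tau\}}
+2N^Q\sum_{|\mathcal S|=Q}\ \prod_{c\in\mathcal S}\vartheta_c.
\]
The product $\prod_{c\in\mathcal S}(\iota_c-\psi_c)$ is bounded by $1$ and
is a Borel function of $J_S\omega$, where $S$ is the set of centers of the
cells in $\mathcal S$. Likewise $\ind_{\{|L_c|\le\tau\}}$ is a function of
$J_{\{t_c\}}\omega$. By Step~2 and \eqref{eq:scales}, both $\Gamma$ and
$\Ecal$ are admissible.

If fewer than $Q$ cells have $\iota_c\ne\psi_c$, every omitted term
vanishes and $\Gamma=\prod_c\iota_c$. Otherwise \eqref{eq:active} shows that
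the second term of $\Ecal$ is at least $2N^Q$, whereas
$|\Gamma-\prod_c\iota_c|\le N^Q+1$. Together with \eqref{eq:step1}, this
proves (i).

\emph{Step 4: expected error.} Each one-sided supremum in $L_c(Z+v)$ equals
$\pm Z(t_c)$ plus a function of the derivatives of $Z$ of orders
$1,\dots,m-1$ at $t_c$. Conditioning on these derivatives and using
\eqref{eq:noise} gives $\PP\{|L_c(Z+v)|\le\tau\}\le C\tau$. Next, if
$\norm\omega_p\le1/\delta$ and $\vartheta_c(\omega)\ne0$, then
$|M_c(\omega)|\le4\delta$. By Fernique's theorem,
$\PP\{\norm{Z+v}_p>1/\delta\}=O(\delta^\infty)$ for $\norm v_p\le2$.
Lemma~\ref{lem:contacts} and \eqref{eq:scales} now yield
\[
\overline\Ecal(v)\le CN\tau
+CN^{2Q}\bigl\{\delta^{q/2}+O(\delta^\infty)\bigr\}\le C\delta^K.\qedhere
\]
\end{proof}

\subsection{Smoothness and stability}

\begin{theorem}[Smoothness of band probabilities]\label{thm:smooth}
Assume $(H_p)$, with $p$ as in \eqref{eq:parameters}, and let $3j<K$. For
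every band $A$, the function $G_A$ is $j$ times continuously differentiable
on $C^p(I)$, and
\[
\sup_A\ \sup_{v\in C^p(I)}\norm{D^jG_A(v)}<\infty.
\]
Moreover, the functionals of Theorem~\ref{thm:reduction} satisfy
\begin{equation}\label{eq:approx}
\norm{D^j(G_A-\overline\Gamma)(v)}+\norm{D^j\overline\Ecal(v)}
\le C\delta^{K-3j},\qquad\norm v_p<1.
\end{equation}
\end{theorem}
\begin{proof}
Write $\Gamma_\delta$ to show the scale. Apply
Theorem~\ref{thm:reduction} with $\omega'=\omega=Z+v$, and use
$|\Gamma_\delta|\le C/\delta$ on the event $\{\norm{Z+v}_p>1/\delta\}$.
This gives $|G_A-\overline\Gamma_\delta|\le C\delta^K$ on the ball of
radius $2$.

Let $g$ be either $\overline\Gamma_\delta-\overline\Gamma_{\delta/2}$ or
$\overline\Ecal$. On that ball, $|g|\le C\delta^K$, and
Proposition~\ref{prop:regression} gives
$\norm{D^{K+1}g}\le C\delta^{-2K-3}$. Lemma~\ref{lem:interpolation}, with
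$l=K$ and $s=\delta^3$, gives $\norm{D^jg}\le C\delta^{K-3j}$ on the unit
ball. Summing over the scales $2^{-i}\delta$ shows that
$\overline\Gamma_{2^{-i}\delta}$ converges uniformly on the open unit ball
together with its first $j$ derivatives. The limit is $G_A$, and
\eqref{eq:approx} follows.

Taking $\delta=\delta_0$ in \eqref{eq:approx} and
Proposition~\ref{prop:regression} bounds $D^jG_A(0)$ uniformly in $A$. The
identity $G_A(v_0+v)=G_{A-v_0}(v)$ transfers differentiability and the
bound to every $v_0$.
\end{proof}

\begin{theorem}[Density of the maximum]\label{thm:max}
For all $d,k\ge1$ there is $p\le C_dk^3$ with the following property. Let
$T_0$ be a compact subset of a smooth $d$-manifold, and let $Z$ be a
centered Gaussian field with $C^p$ paths that satisfies $(H_p)$ on $T_0$.
For every nonempty $T\subset T_0$ and every bounded $\mu:T\to\R$, the
function $F$ in \eqref{eq:F} belongs to $C^k(\R)$. Its first $k$
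derivatives are bounded by a constant independent of $T$ and $\mu$.

If the hypotheses hold for every $p$, then the maximum has a density in the
Schwartz class.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:extension} and a rescaling, we may work on a unit cube.
Apply Theorem~\ref{thm:smooth} with $K=3k+1$ to \eqref{eq:FG}. The bound on
$p$ follows from \eqref{eq:parameters}.

For the last statement, Fernique's theorem gives
$1-F(u)+F(-u)\le Ce^{-u^2/C}$ for $u>0$, where $C$ may now depend on $\mu$.
For $j\ge1$ and large $|u|$, Lemma~\ref{lem:interpolation} with $l=j$ and
$s=|u|^{-r}$ gives $|F^{(j)}(u)|\le C(|u|^{rj}e^{-u^2/C}+|u|^{-r})$. The
exponent $r$ is arbitrary.
\end{proof}

The next result is a global counterpart of the stability of local peak
heights in \cite[Theorem~6.3]{CYC}, near a nondegenerate field. Let
$\mathcal H_p$ be the $L^2$ Sobolev space of order $p+d$ on the cube. It is
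a Hilbert space that embeds continuously in $C^p(I)$.

\begin{corollary}[Stability in the covariance]\label{cor:cov}
Take $K=7$ in \eqref{eq:parameters}. Let $Z$ and $Z'$ be centered Gaussian
elements of $\mathcal H_p$, where $Z$ satisfies $(H_p)$. Let $\Delta$ be
the trace norm of the difference of their covariance operators. Then
\[
\sup_A\bigl|\PP\{Z\in A\}-\PP\{Z'\in A\}\bigr|\le C\Delta,
\]
where $C$ does not depend on $Z'$.
\end{corollary}
\begin{proof}
We may assume that $\Delta$ is small. Then $Z'$ satisfies \eqref{eq:jets}
with $\varepsilon_*/2$, and $\E\norm{Z'}_p^2\le C$. The proof of
Theorem~\ref{thm:smooth} uses the Gaussian law only through these two
bounds, so it applies uniformly to the band probabilities $G_A'$ of $Z'$.
Split the difference of the covariances into its positive and negative
parts. This gives independent centered Gaussian elements $U,U'$ such that
$Z+U$ and $Z'+U'$ have the same law and
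$\E\norm U_p^2+\E\norm{U'}_p^2\le C\Delta$. Thus
$\E\,G_A(U)=\E\,G_A'(U')$. By Taylor's formula, the two sides are within
$C\Delta$ of $G_A(0)$ and $G_A'(0)$, respectively.
\end{proof}

\section{Singular jet laws}\label{sec:singular}
Hypothesis $(H_2)$ fails for fields that solve a linear second-order
equation, such as random plane waves and the other singular fields
classified in \cite{CYC}. For centered fields, dilation can replace the
missing Gaussian noise. Radial arguments are classical for fields of finite
rank, and we combine one with polynomial approximation.

\begin{theorem}[Centered fields]\label{thm:singular}
Let $Z$ be any centered Gaussian field with paths in $C^r(I)$, let
$T\subset I$ be nonempty, and let $\mu=0$. Then $F$ is of class $C^k$ on
$\R\setminus\{0\}$ for every integer $1\le k<2r/d$.
\end{theorem}
\begin{proof}
The function $F$ is log-concave, because Gaussian measures are log-concave
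\cite{Bo}. The support of the law of $Z$ is a linear space, so on each open
half line $F$ is either positive or identically zero. Hence $F$ is locally
Lipschitz on $\R\setminus\{0\}$.

Assign each point of $T$ to one cell of side $\rho$ containing it, and
replace $Z$ there by its Taylor polynomial of degree $r-1$ at the center.
Let $F_\rho$ be the distribution function of the new supremum. The uniform
error is at most $C\rho^r\norm Z_r$. By Fernique's theorem,
$|F-F_\rho|\le C\rho^r\log(1/\rho)$ on compact subsets of
$\R\setminus\{0\}$ for small $\rho$.

The new field is a linear image of a standard Gaussian vector in $\R^\ell$,
with $1\le\ell\le C\rho^{-d}$, and its supremum is positively homogeneous
in that vector. Hence there are Borel sets $B_\pm\subset\R^\ell$ with
\[
F_\rho(\pm e^x)=(2\pi)^{-\ell/2}\int_{B_\pm}
\exp\bigl\{\ell x-e^{2x}|y|^2/2\bigr\}\dd y.
\]
The right side is holomorphic for
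$|\operatorname{Im}x|<1/(2\sqrt\ell)$, where its modulus is at most
$\{\cos(2\operatorname{Im}x)\}^{-\ell/2}\le2$. By Cauchy's estimate, its
$j$th derivative on the real axis is at most $C_j\rho^{-jd/2}$.

Choose $\theta\in(d/2,r/k)$ and apply Lemma~\ref{lem:interpolation} to
$x\mapsto(F_\rho-F_{\rho/2})(\pm e^x)$ with $s=\rho^\theta$. On compact
sets, the derivatives of order at most $k$ are bounded by
\[
C\rho^{r-k\theta}\log(1/\rho)+C\rho^{(l+1)(\theta-d/2)-k\theta}.
\]
For large $l$ both exponents are positive. Summing over dyadic $\rho$
proves the theorem.
\end{proof}

\paragraph{A singular level inside the support.}
Let $Z(t)=\zeta_1\cos(\pi t/2)+\zeta_2\sin(\pi t/2)$ with independent
standard normal coefficients. Take $T=\{0,1/2,1\}$, $\mu(0)=\mu(1)=0$ and
$\mu(1/2)=\mu_0$, and put $u_*=-(1+\sqrt2)\mu_0$. The constraint at $1/2$
removes from the quadrant $\{\zeta_1,\zeta_2\le u\}$ a right triangle with
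legs $(2-\sqrt2)(u-u_*)_+$. Therefore, as $u\to u_*$,
\[
F(u)=\PP\{\zeta_1\le u\}^2-c_*(u-u_*)_+^2\{1+o(1)\},\qquad c_*>0,
\]
and $F$ is not of class $C^2$ near $u_*$. The case $\mu_0=0$ shows that
level zero must be excluded in Theorem~\ref{thm:singular}. The general case
shows that, without nondegeneracy, Theorem~\ref{thm:max} can fail at any
level.

\section{Sums of independent fields}\label{sec:sums}
Let $\xi_1,\xi_2,\dots$ be independent copies of a random field $\xi$, and
put $S_n=n^{-1/2}(\xi_1+\dots+\xi_n)$.

\begin{assumption}[Moments and nondegeneracy]\label{ass:sums}
The field $\xi$ is centered, its paths lie in $C^\infty(I)$, and
$\E\norm\xi_p^l<\infty$ for all $p,l$. Moreover, $\Var(\Lambda\xi)>0$ for
every nonzero jet functional $\Lambda$.
\end{assumption}

The centered Gaussian field $Z$ with the covariance of $\xi$ then satisfies
$(H_p)$ for every $p$. The Marcinkiewicz--Zygmund inequality in
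$\mathcal H_p$ gives
\begin{equation}\label{eq:MZ}
\sup_n\E\norm{S_n}_p^l<\infty\qquad\text{for all }p,l.
\end{equation}
We say that $\xi$ satisfies the \emph{Cram\'er condition} if, for all
$Q,m\ge1$ and $\sigma>0$,
\begin{equation}\label{eq:cramer}
\sup\bigl\{|\E e^{\ii\Lambda\xi}|:\Lambda\in V_S,\ |S|\le Q,\
\Var(\Lambda\xi)\ge\sigma^2\bigr\}<1.
\end{equation}

\subsection{Removing high frequencies}
Regression is no longer available for $S_n$, and a Fourier estimate takes
its place. Fix $Q$, $m$ and $p=Qm$. In each dimension, fix a real, even
Schwartz function $\kappa$ whose Fourier transform equals $1$ on the unit
ball. Let $\kappa_\delta$ be its dilation to scale $\delta^4$, with
integral $1$. For an elementary functional \eqref{eq:elementary}, put
\[
\Phi^\sharp(\omega)=(f*\kappa_\delta)(J_S\omega)\,\psi(\omega),
\]
and apply this operation term by term to admissible functionals. Then, for
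admissible $\Phi$,
\begin{equation}\label{eq:sharp}
\sup\norm{D^j\Phi^\sharp}\le C_j\delta^{-1-4j},\qquad
\sup\norm{D^j(\overline{\Phi^\sharp}-\overline\Phi)}=O(\delta^\infty).
\end{equation}
The first bound is the Leibniz rule. For the second, an elementary term
contributes $\int f\,(w*\kappa_\delta-w)\dd x$, with $w$ as in
\eqref{eq:w}. All moments of $\kappa$ of positive order vanish, so Taylor's
formula bounds the $j$th derivative of this integral by
$C\delta^{4l}\delta^{-2l-2j}$ for every $l$.

Let $Y$ be a random polynomial in $\Pcal_p$, independent of everything
else, whose density is a Schwartz function with Fourier transform supported
in the unit ball. Such a density is obtained by normalizing the squared
modulus of the Fourier transform of a bump function. By \eqref{eq:jets} and
Taylor's formula, there is $c_0>0$ such that
\begin{equation}\label{eq:cf}
|\E e^{\ii\Lambda\xi}|\le e^{-\varepsilon_*|\Lambda|^2/4}
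\qquad\text{for }\Lambda\in V_S,\ |\Lambda|\le c_0.
\end{equation}

\begin{lemma}[Smoothing for sums]\label{lem:fourier}
Under Assumption~\ref{ass:sums}, let $\delta=n^{-\beta}$ with
$0<\beta\le1/8$ fixed, and let $W=S_n+\eta Y$. Suppose that either
\begin{enumerate}[label=(\alph*)]
\item $\eta=1/(c_0\sqrt n)$, or
\item \eqref{eq:cramer} holds and $\eta=n^{-B}$ for a fixed $B\ge1$.
\end{enumerate}
Then $\E\,\Phi(W)-\E\,\Phi^\sharp(W)=O(\delta^\infty)$, uniformly over
admissible $\Phi$.
\end{lemma}
\begin{proof}
It suffices to treat an elementary $\Phi$. We split off a short block of
summands, a standard device for nonlinear statistics; see \cite{BGPR}. Put
\[
n_1=\lceil n\delta^6\rceil\ge\delta^{-2},\qquad
R=n^{-1/2}\sum_{i\le n_1}\xi_i+\eta Y,\qquad W_0=W-R.
\]
Since $\eta\le C\delta^4$, \eqref{eq:MZ} gives
$\E\norm R_p^l\le C_l\delta^{3l}$ for every $l$. Fix $l$ and set
\[
\psi_l=\sum_{j<l}\frac1{j!}D^j\psi(W_0)[R,\dots,R].
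\]
Then $\E|\psi(W)-\psi_l|\le C\delta^l$ and $\E\psi_l^2\le C$. Define the
signed measure $\nu(E)=\E[\psi_l\ind_{\{J_SW\in E\}}]$. As $\kappa$ is even,
\begin{equation}\label{eq:TV}
|\E\,\Phi(W)-\E\,\Phi^\sharp(W)|
\le C\delta^l+\norm{\nu-\nu*\kappa_\delta}_{\mathrm{TV}}.
\end{equation}

The Fourier transform of $\nu$ is
$\widehat\nu(\lambda)=\E[\psi_le^{\ii\Lambda W}]$, where
$\Lambda=\lambda^\top J_S$ and $|\Lambda|=|\lambda|$. Expand $\psi_l$
multilinearly into at most $l(n+1)^l$ terms. Each term is a polynomial in
$Y$, so integrating first over $Y$ shows that $\widehat\nu(\lambda)=0$ for
$|\lambda|>1/\eta$. Each term also involves fewer than $l$ of
$\xi_1,\dots,\xi_{n_1}$, and the others occur only in the exponential.
Hence
\[
|\widehat\nu(\lambda)|\le C(n\delta^{-2})^l\,
\bigl|\E e^{\ii\Lambda\xi/\sqrt n}\bigr|^{n_1-l}.
\]
For large $n$ and $\delta^{-4}\le|\lambda|\le1/\eta$, the last factor is at
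most $\exp(-\delta^{-2}/C)$. This follows from \eqref{eq:cf} when
$|\lambda|\le c_0\sqrt n$. The remaining range occurs only in case (b),
where it follows from \eqref{eq:jets} and \eqref{eq:cramer}.

The Fourier transform of $\nu-\nu*\kappa_\delta$ vanishes outside this
range of $\lambda$, and $n$ and $1/\eta$ are bounded by fixed powers of
$1/\delta$. By Fourier inversion, $\nu-\nu*\kappa_\delta$ has a density that
is uniformly $O(\delta^\infty)$. Its variation on the ball of radius
$1/\delta$ is therefore $O(\delta^\infty)$. The same holds outside this
ball, because $\kappa$ decays rapidly and Cauchy--Schwarz and \eqref{eq:MZ}
give $|\nu|(\{|x|>1/(2\delta)\})=O(\delta^\infty)$. Since $l$ in
\eqref{eq:TV} is arbitrary, the lemma follows.
\end{proof}

\subsection{Berry--Esseen bound and Edgeworth expansions}
For a smooth function $\Psi$ on $C^p(I)$, define the commuting operators
\[
\mathsf M_j\Psi(v)=\frac1{j!}\E\,D^j\Psi(v)[\xi,\dots,\xi],\qquad
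\mathsf G_j\Psi(v)=\frac1{j!}\E\,D^j\Psi(v)[Z,\dots,Z].
\]
They agree for $j\le2$, because $\xi$ and $Z$ have the same mean and
covariance operator in $\mathcal H_p$. The Edgeworth operators
$\mathsf P_j$ are defined by the identities of formal power series
\begin{equation}\label{eq:formal}
\sum_{j\ge0}s^j\mathsf M_j
=\Bigl(\sum_{j\ge0}s^j\mathsf G_j\Bigr)
\Bigl(1+\sum_{j\ge3}s^j\mathsf B_j\Bigr),\qquad
\sum_{j\ge0}s^j\mathsf P_j=\Bigl(1+\sum_{j\ge3}s^j\mathsf B_j\Bigr)^{1/s^2}.
\end{equation}
Thus $\mathsf P_0=1$, $\mathsf P_1=\mathsf M_3$, and $\mathsf P_j$ has
order at most $3j$. By Theorem~\ref{thm:smooth}, each number
$\mathsf P_jG_A(0)$ is well defined and bounded uniformly in $A$.

\begin{theorem}[Normal approximation over bands]\label{thm:edge}
Suppose Assumption~\ref{ass:sums} holds.
\begin{enumerate}[label=(\roman*)]
\item There is $C$ such that
$\sup_A|\PP\{S_n\in A\}-\PP\{Z\in A\}|\le Cn^{-1/2}$ for all $n$.
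\item If \eqref{eq:cramer} also holds, then for every $k\ge1$ there is
$C_k$ such that, for all $n$,
\[
\sup_A\Bigl|\PP\{S_n\in A\}-\sum_{j=0}^kn^{-j/2}\,\mathsf P_jG_A(0)\Bigr|
\le C_kn^{-(k+1)/2}.
\]
\end{enumerate}
The suprema are over all bands. In particular, they include the events
$\{\sup_T(\mu+S_n)\le u\}$ and $\{\sup_T|S_n|\le u\}$ for all $T$, $\mu$
and $u$.
\end{theorem}
\begin{proof}
We may assume that $n$ is large. For (i), take $k=0$.

\emph{Step 1: parameters.} Let $r\ge3k+3$ be a number of derivatives that
suffices in Lemma~\ref{lem:edge} at order $k+1$. It depends only on $k$,
and not on $p$. Put
\[
\delta=n^{-1/(8r+2)},\qquad K=3r+(8r+2)(k+1),
\]
so that $\delta^{-1-4r}=\sqrt n$ and $\delta^{K-3r}=n^{-k-1}$. Define
$Q,m,p$ by \eqref{eq:parameters}, and let $\Gamma,\Ecal$ be given by
Theorem~\ref{thm:reduction}. Let $W=S_n+\eta Y$, with $\eta=1/(c_0\sqrt n)$
for (i) and $\eta=n^{-K-2}$ for (ii). In both cases
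$\eta\le Cn^{-(k+1)/2}$.

\emph{Step 2: expansion of the reduced functionals.} Let $\Phi$ be $\Gamma$
or $\Ecal$. Replace $\Phi$ by $\Phi^\sharp$ using Lemma~\ref{lem:fourier},
apply Lemma~\ref{lem:edge} conditionally on $Y$, and use both parts of
\eqref{eq:sharp}. This gives
\[
\E\,\Phi(W)=\sum_{j=0}^{k+1}n^{-j/2}\,\E\,\mathsf P_j\overline\Phi(\eta Y)
+O(n^{-(k+1)/2}).
\]
The event $\{\norm{\eta Y}_p\ge1\}$ contributes $O(\delta^\infty)$, by
Proposition~\ref{prop:regression} and the decay of the density of $Y$. Off
this event, \eqref{eq:approx} allows us to replace $\overline\Gamma$ by
$G_A$ and $\overline\Ecal$ by $0$, with error $O(n^{-k-1})$. The first $r$
derivatives of $G_A$ are uniformly bounded. We may therefore drop the term
$j=k+1$ and replace $\eta Y$ by $0$ in the others, obtaining
\begin{equation}\label{eq:expanded}
\E\,\Gamma(W)=\sum_{j=0}^kn^{-j/2}\,\mathsf P_jG_A(0)+O(n^{-(k+1)/2}),
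\qquad\E\,\Ecal(W)=O(n^{-(k+1)/2}).
\end{equation}

\emph{Step 3: proof of (ii).} Outside an event of probability
$O(\delta^\infty)$, we have $\norm W_p\le1/\delta$ and
$\norm{\eta Y}_0\le\delta^{K+1}$. There Theorem~\ref{thm:reduction}(i)
gives $|\ind_A(S_n)-\Gamma(W)|\le\Ecal(W)$. Since $|\Gamma|\le C/\delta$
everywhere, \eqref{eq:expanded} proves (ii).

\emph{Step 4: proof of (i).} The same argument with $\omega'=\omega=W$
gives $\PP\{W\in A\}=G_A(0)+O(n^{-1/2})$. Put
$e(A)=\PP\{S_n\in A\}-\PP\{Z\in A\}$ and $\Delta_n=\sup_A|e(A)|$. Since
$G_A$ is uniformly Lipschitz,
\begin{equation}\label{eq:smoothed}
\sup_A|\E\,e(A-\eta Y)|\le Cn^{-1/2}.
\end{equation}
We remove $Y$ by the usual smoothing argument \cite{BR}. For $s\in\R$, let
$A^s$ be the band with barriers $a-s$ and $b+s$. Applying
Theorem~\ref{thm:smooth} to the two one-sided bands gives
$\PP\{Z\in A^s\setminus A^{s'}\}\le C(s-s')$ for $s>s'$. Choose $s=C\eta$
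with $\PP\{\norm{\eta Y}_0\le s\}\ge3/4$. On this event,
\[
A\subset A^s-\eta Y\subset A^{2s},\qquad
A^{-2s}\subset A^{-s}-\eta Y\subset A.
\]
Hence $e(A^s-\eta Y)\ge e(A)-Cs$ and $e(A^{-s}-\eta Y)\le e(A)+Cs$. Use the
first inequality if $e(A)\ge0$ and the second otherwise, and bound $|e|$ by
$\Delta_n$ off the event. By \eqref{eq:smoothed},
\[
\tfrac34|e(A)|\le\tfrac14\Delta_n+Cn^{-1/2}.
\]
Taking the supremum over $A$ proves (i).
\end{proof}

The rate in (i) is optimal in general, as a barrier at a single point with
nonzero skewness shows. The first correction in (ii) is
$\E\,D^3G_A(0)[\xi,\xi,\xi]/(6\sqrt n)$. It vanishes for symmetric $\xi$,
and the Gaussian approximation then has error $O(1/n)$.

\subsection{Fields satisfying the Cram\'er condition}

\paragraph{Random series.} Let $\xi=\sum_j\zeta_jf_j$ satisfy
Assumption~\ref{ass:sums}, where the $f_j$ are deterministic and the
$\zeta_j$ are independent copies of a centered variable with unit variance
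and a density. There is $c_1>0$ with
$|\E e^{\ii s\zeta_1}|\le\exp\{-c_1\min(s^2,1)\}$ for all $s$. Taking the
product over $j$ gives
$|\E e^{\ii\Lambda\xi}|\le\exp\{-c_1\min(\Var(\Lambda\xi),1)\}$, which
implies \eqref{eq:cramer}.

\paragraph{Analytic empirical processes.} Let $\xi=g(\cdot,U)$ satisfy
Assumption~\ref{ass:sums}, where $g$ is real-analytic on $\R^d\times\R^{d'}$
and $U$ has a density on $\R^{d'}$. Suppose \eqref{eq:cramer} fails along
functionals $s_i\Lambda_i$, with $|\Lambda_i|=1$ and $s_i>0$. As in
Lemma~\ref{lem:jets}, we may assume that $\Lambda_i$ converges weak-$*$ to
a nonzero jet functional $\Lambda$, and that $s_i\to s\in(0,\infty]$. The
phases $x\mapsto\Lambda_ig(\cdot,x)$ converge locally in $C^2$ to
$\theta(x)=\Lambda g(\cdot,x)$. This function is analytic and nonconstant,
so $\nabla\theta\ne0$ almost everywhere.

If $s<\infty$, then $|\E e^{\ii s\theta(U)}|=1$, which is impossible since
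$\theta(U)$ has no atoms. If $s=\infty$, approximate the density of $U$ in
$L^1$ by smooth functions compactly supported in $\{\nabla\theta\ne0\}$.
One integration by parts then gives $\E e^{\ii s_i\Lambda_i\xi}\to0$, again
a contradiction. Thus \eqref{eq:cramer} holds. This covers the centered
Gaussian kernel density estimator with a fixed bandwidth.

\section{Discussion}\label{sec:discussion}
The proofs use two properties of a nondegenerate smooth field. Near
contacts in many cells are rare, and within a cell the field is very close
to its Taylor polynomial. Together they confine the discontinuity of a band
indicator to a bounded number of jets, where Gaussian regression
applies. No Rice formula and no classification of degenerate maxima is
needed, which is why the parameter set and the barriers can be arbitrary.

Several questions remain. We do not know whether a number of path
derivatives linear in $k$ suffices in Theorem~\ref{thm:max}. For singular
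jet laws with a general mean, we have not described the set of singular
levels. In the example of Section~\ref{sec:singular}, the singular level is
$\Lambda\mu$, where $\Lambda Z=0$ and $\Lambda1=1$; the endpoint of the
peak height support in \cite[Theorem~5.4]{CYC} has the same form. Finally,
Theorem~\ref{thm:edge} concerns a fixed law of the summands. Applications
to the bootstrap or to shrinking bandwidths would require uniform versions
of it.

\appendix
\section{Two estimates for smooth functions}\label{app}
The first estimate is an inequality of Landau--Kolmogorov type.

\begin{lemma}[Interpolation]\label{lem:interpolation}
Let $g$ be of class $C^{l+1}$ on a ball of radius $2$ in a Banach space.
For $j\le l$, $0<s\le1$ and $v$ in the concentric unit ball,
\[
\norm{D^jg(v)}\le C_l\bigl(s^{-j}\sup|g|+s^{l+1-j}\sup\norm{D^{l+1}g}\bigr).
\]
\end{lemma}
\begin{proof}
For a unit vector $h$, the Taylor polynomial of degree $l$ of
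$x\mapsto g(v+xsh)$ is bounded on $[0,1]$ by
$\sup|g|+s^{l+1}\sup\norm{D^{l+1}g}$. All norms on polynomials of degree at
most $l$ are equivalent, so its coefficients $s^jD^jg(v)[h,\dots,h]/j!$
obey the same bound up to a constant. Polarization completes the proof.
\end{proof}

The second is the Edgeworth expansion for smooth functionals; G\"otze
\cite{Go} proves sharper versions. We use Bergstr\"om's method \cite{Be},
which shows that the number of derivatives does not depend on the space.

\begin{lemma}[Expansion for smooth functionals]\label{lem:edge}
For every $k\ge1$ there is $r$, depending only on $k$, with the following
property. Under Assumption~\ref{ass:sums}, for every $p$ and every function
$\Psi$ on $C^p(I)$ with bounded derivatives of all orders,
\[
\sup_v\Bigl|\E\,\Psi(S_n+v)-\sum_{j=0}^kn^{-j/2}\,\mathsf P_j\overline\Psi(v)\Bigr|
\le Cn^{-(k+1)/2}\max_{j\le r}\sup\norm{D^j\Psi}.
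\]
\end{lemma}
\begin{proof}
We may assume $n>k$. Put $s=n^{-1/2}$, and define
$\mathsf U\Psi(v)=\E\,\Psi(v+s\xi)$ and $\mathsf N\Psi(v)=\E\,\Psi(v+sZ)$.
These operators commute with each other and with all $\mathsf M_j$ and
$\mathsf G_j$. They are contractions of each space $C_b^j$ of functions
with $j$ bounded continuous derivatives.

Call an operator $O(s^l)$ if, for some loss $j_0$ and every $j$, it maps
$C_b^{j+j_0}$ to $C_b^j$ with norm at most $C_js^l$. Under composition, the
exponents add and the losses add. All losses below depend only on $k$. Put
$\mathsf D=\mathsf U-\mathsf N$ and
$\mathsf R=\sum_{j=3}^{k+2}s^j\mathsf B_j$. Taylor's formula and
\eqref{eq:formal} give
\[
\mathsf D=\mathsf N\mathsf R+O(s^{k+3})=O(s^3).
\]
For commuting operators we have the polynomial identity
\[
\mathsf U^n=\sum_{i=0}^k\binom ni\mathsf N^{n-i}\mathsf D^i
+\mathsf D^{k+1}\sum_{j=k}^{n-1}\binom jk\mathsf U^{n-1-j}\mathsf N^{j-k}.
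\]
The coefficients in the last sum add up to $\binom n{k+1}\le s^{-2k-2}$, so
the remainder is $O(s^{k+1})$. For $i\ge1$, replacing $\mathsf D^i$ by
$(\mathsf N\mathsf R)^i$ changes the $i$th term by
$O(s^{-2i+3(i-1)+k+3})=O(s^{k+i})$. Therefore
\[
\mathsf U^n=\mathsf N^n\sum_{i=0}^k\binom{s^{-2}}i\mathsf R^i+O(s^{k+1}).
\]
The $i$th summand is a polynomial in $s$ divisible by $s^i$. By
\eqref{eq:formal}, the coefficient of $s^j$ in the sum is $\mathsf P_j$ for
$j\le k$. Since $\mathsf U^n\Psi(v)=\E\,\Psi(S_n+v)$ and
$\mathsf N^n\Psi=\overline\Psi$, the lemma follows.
\end{proof}

\end{document}
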